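# The Widom formula for periodic Schrödinger operators in every dimension and at every Fermi energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pfirsch and Sobolev proved a two-term Szegő formula for the Fermi projection of a one-dimensional Schrödinger operator with a smooth periodic potential. We prove such a formula in every dimension and at every Fermi energy, for singular electric and bounded magnetic periodic potentials. No assumption is made on the Fermi surface: critical points, band crossings and conical points are allowed. For test functions that are Lipschitz at 0 and 1, the spatial region may be any set of finite measure and finite perimeter. For Hölder test functions, which include all Rényi entropies, we require its boundary to have finite Minkowski content. The coefficient of $L^{d-1}\log L$ is explicit. Whenever it vanishes for the entropy, the entropy is $O(L^{d-1})$.

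## 1. Introduction and results

Let $H$ be a Schrödinger operator in $L^2(\mathbb R^d)$, let $P=1_{(-\infty,\mu)}(H)$, and let $\Lambda\subset\mathbb R^d$. Put
$$B_L=1_{L\Lambda}P1_{L\Lambda},\qquad I(h)=\int_0^1\frac{h(t)-th(1)}{t(1-t)}\,dt .$$
We study $\operatorname{tr}h(B_L)$ as $L\to\infty$. For the Rényi functions $\eta_\alpha(t)=(1-\alpha)^{-1}\log(t^\alpha+(1-t)^\alpha)$, with $\eta_1$ defined as the limit, this trace is the entanglement entropy of the Fermi gas in $L\Lambda$.

### Previous results

Pfirsch and Sobolev [PS] treated $d=1$, a periodic potential $V\in C^\infty$, and $\Lambda=(-1,1)$. Let $h$ be piecewise continuous, Hölder continuous at $0$ and $1$, with $h(0)=0$. For $\mu$ in the interior of the spectrum they proved
$$\operatorname{tr}h(B_L)=2L\,h(1)\mathcal N(\mu)+\pi^{-2}I(h)\log L+o(\log L),$$
where $\mathcal N$ is the integrated density of states. For all other $\mu$ the last two terms are replaced by $O(1)$.

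The known results in higher dimensions concern other operators.

* For Fourier multipliers, Widom [W] conjectured the extension of the one-dimensional formula of Landau and Widom [LW], and Sobolev [So1, So3] proved it. The entropy formula predicted in [GK] was proved in [LSS]. Bollmann and Müller treated matrix symbols that are smooth up to a piecewise smooth jump surface [BM1], and the free Dirac operator [BM2].
* Fournais, Larsen, Seiringer and Solovej [FLSS] extended the scalar formula, for polynomial $h$, to sets of finite perimeter. Kulikov and Larsen [KL] reached very rough $h$ when one of the two sets is a finite union of parallelepipeds.
* Müller and Schulte [MS] treated compactly supported potentials. Deleporte and Lambert [DL] and Ma and Zheng [MZ] treated semiclassical potential wells.

The periodic problem for $d\ge2$ was left to future work in [PS], and was recorded as unknown in July 2026 in [PfS, §1]. We solve it here.

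### Setting

Let $d\ge1$ and let $\Gamma\subset\mathbb R^d$ be a lattice. Let
$$H=(-i\nabla-A)^2+V,$$
defined by its quadratic form on $H^1(\mathbb R^d)$. Here $A$ and $V$ are real and $\Gamma$-periodic, $A\in L^\infty$, and $V\in L^{p_0}_{\rm loc}$ for some $p_0\ge1$ with $p_0>d/2$.

Let $\Gamma^*=\{k:k\cdot\Gamma\subset2\pi\mathbb Z\}$. For $k\in\mathbb R^d/\Gamma^*$ let $H(k)$ be the Bloch fibre. It acts in $\mathcal K=L^2(\text{period cell})$ with $k$-quasiperiodic boundary conditions, and has eigenvalues $E_1(k)\le E_2(k)\le\cdots$. Fix any $\mu\in\mathbb R$ and put
$$p(k)=1_{(-\infty,\mu)}(H(k)),\qquad \mathcal N(\mu)=(2\pi)^{-d}\int\operatorname{rank}p(k)\,dk .$$

**Definition.** A point $k$ belongs to the *effective Fermi surface* $F$ if, near $k$, there are a real-analytic function $t$ with $t(k)=0$, $\nabla t(k)\neq0$, and real-analytic projection-valued functions $p_\pm$ such that
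$$p=p_\pm\ \text{ on }\{\pm t>0\},\qquad p_+(k)\ne p_-(k).$$
For $k\in F$ put $n(k)=\nabla t(k)/|\nabla t(k)|$ and $m(k)=\operatorname{rank}\,(p_+(k)-p_-(k))$.

Near each of its points $F$ coincides with $\{t=0\}$. So $F$ is either empty or an analytic hypersurface with unit normal $\pm n$. It is contained in $\{k:\mu\in\operatorname{spec}H(k)\}$, because $p$ is continuous elsewhere. If $\mu=E_j(k)$ is a simple eigenvalue and $\nabla E_j(k)\ne0$, then $k\in F$ and $m(k)=1$. Thus at regular energies $F$ is the usual Fermi surface.

Throughout, $\Lambda$ is a measurable set of finite perimeter with $0<|\Lambda|<\infty$. Its reduced boundary is $\partial^*\Lambda$ and its outer normal is $\nu$. Put
$$W=\frac1{(2\pi)^{d+1}}\int_{\partial^*\Lambda}\int_F m(k)\,|n(k)\cdot\nu(x)|\,d\mathcal H^{d-1}(k)\,d\mathcal H^{d-1}(x).$$
Some statements need the following condition, which holds for every bounded Lipschitz domain.

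**(M)** $\Lambda$ is bounded, and $|\{x:\operatorname{dist}(x,\partial\Lambda)<\varepsilon\}|\le C\varepsilon$ for $0<\varepsilon\le1$.

### New results

**Theorem 1.** *Let $h:[0,1]\to\mathbb C$ be Riemann integrable, with $|h(t)-th(1)|\le C[t(1-t)]^\gamma$ for some $\gamma\in(0,1]$. If $\gamma<1$, assume* (M). *Then $W<\infty$ and*
$$\operatorname{tr}h(B_L)=h(1)\,\mathcal N(\mu)\,|\Lambda|\,L^d+W\,I(h)\,L^{d-1}\log L+o(L^{d-1}\log L).$$

**Theorem 2.** (a) *$W>0$ if and only if $F\ne\emptyset$. This is the case whenever $\min E_j<\mu<\max E_j$ for some $j$, hence for all $\mu$ in the spectrum outside a discrete set.*

(b) *If $F=\emptyset$, then under the hypotheses of Theorem 1,*
$$\operatorname{tr}h(B_L)=h(1)\,\mathcal N(\mu)\,|\Lambda|\,L^d+O(L^{d-1}).$$

We write $\|\cdot\|_q$ for the Schatten (quasi-)norms.

**Theorem 3.** *Assume* (M). *For $0<q\le1$ and $L\ge2$,*
$$\|[1_{L\Lambda},P]\|_q^q\le C_qL^{d-1}\log L .$$
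*If $F=\emptyset$, the factor $\log L$ can be omitted.*

Since $I(\eta_\alpha)=\frac{\pi^2}6(1+\alpha^{-1})$ (see [LSS]), we obtain a dichotomy for the entropy. Under (M), for every $\mu$ and every $\alpha>0$,
$$\operatorname{tr}\eta_\alpha(B_L)\sim\tfrac{\pi^2}{6}(1+\alpha^{-1})\,W\,L^{d-1}\log L\quad\text{if }F\neq\emptyset,\qquad \operatorname{tr}\eta_\alpha(B_L)=O(L^{d-1})\quad\text{if }F=\emptyset .$$
The second case includes gapless systems. For example, it applies when $d\ge2$ and the level $\mu$ is attained only at finitely many Dirac points.

To compare with [PS], let $d=1$, $A=0$, $V\in L^2_{\rm loc}$ and $\Lambda=(-1,1)$. By the band structure recalled in [PS], $F$ consists of two points with $m=1$ when $\mu$ is inside a band. It consists of one point with $m=2$ when two bands touch at $\mu$, and it is empty otherwise. So $W=\pi^{-2}$ in the interior of the spectrum, and Theorems 1 and 2 contain the theorem of [PS] without its smoothness assumption. At a touching point $\operatorname{rank}p$ is constant almost everywhere. This shows why $F$ must be defined through the projections and not through the eigenvalues alone.

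### Method

We write the kernel of $P$ as an integral against the derivative of $p$, which is a measure, and we localise in space with the perimeter measure of $\Lambda$. For polynomial $h$ the trace becomes an integral over boundary points, quasimomenta and length scales. The integrand converges after a blow-up, and only strong operator convergence is needed. Singularities of $p$ are controlled by o-minimal geometry.

Several ingredients are borrowed. The Mellin computation in Lemma 9 goes back to [LW]. The multiscale use of the $q$-triangle inequality follows [So2]; see also [KL]. The final approximation argument follows [LSS, PS]. Lemma 4 is a Vitushkin-type bound, and Lemma 5 uses a device familiar from Yomdin's theory; see [YC]. Step 3 of Proposition 6 is a simple case of multiparameter perturbation theory as in [KP]. We include proofs of all these steps.

## 2. Preliminaries

We use only two properties of $H$, and the theorems hold for every semibounded $\Gamma$-periodic self-adjoint operator that has them.

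**(H1)** For large $c$, the resolvent $(H(k)+c)^{-1}$ is compact and real-analytic in $k$ in operator norm.

**(H2)** $P$ is bounded from $L^2$ to $L^\infty$.

Property (H1) holds because $e^{-ik\cdot x}H(k)e^{ik\cdot x}$ is given by a closed form on $H^1(\mathbb R^d/\Gamma)$ that is polynomial in $k$. For (H2), note that $V$ is in the Kato class. By the diamagnetic inequality, $e^{-H}$ then maps $L^2$ boundedly to $L^\infty$ [Si, §§B.1, B.13], and $P=e^{-H}(e^HP)$.

Let $\Gamma=T\mathbb Z^d$. The change of variables $x\mapsto T^{-1}x$, $k\mapsto T^{\mathsf t}k$ preserves (H1), (H2) and $\mathcal N(\mu)|\Lambda|$. It multiplies $\nu\,d\mathcal H^{d-1}$ by $|\det T|^{-1}T^{\mathsf t}$ and $n\,d\mathcal H^{d-1}$ by $|\det T|\,T^{-1}$, so it preserves $W$. **From now on $\Gamma=\mathbb Z^d$**, and $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$.

Using the cells $C_y=y+[0,1)^d$, $y\in\mathbb Z^d$, we identify $L^2(\mathbb R^d)$ with $\ell^2(\mathbb Z^d;\mathcal K)$. Then $P$ has the matrix
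$$P(y,y')=\hat p(y-y'),\qquad \hat p(z)=(2\pi)^{-d}\int_{\mathbb T^d}e^{ik\cdot z}p(k)\,dk .$$
Let $\rho=\sum_j|f_j|^2$, where $(f_j)$ is an orthonormal basis of the range of $P$. Then
$$\operatorname{tr}(1_EP1_E)=\|1_EP\|_2^2=\int_E\rho \tag{1}$$
for measurable $E$. The function $\rho$ is periodic with mean $\operatorname{tr}\hat p(0)=\mathcal N(\mu)$, and it is bounded by (H2).

For $0<q\le1$ we have the $q$-triangle inequality $\|K+K'\|_q^q\le\|K\|_q^q+\|K'\|_q^q$ [BS, Ch. 11]. Scalar products are linear in the second argument, and $uv^*=\langle v,\cdot\rangle u$. Constants $C$ never depend on $L\ge2$.

Let $\omega=\mathcal H^{d-1}|_{\partial^*\Lambda}$, so that $\nabla1_\Lambda=-\nu\,\omega$. We use De Giorgi's blow-up theorem [Ma, Ch. 15]: for every $x\in\partial^*\Lambda$, as $\varepsilon\to0$,
$$\frac{\Lambda-x}{\varepsilon}\to\{w:w\cdot\nu(x)<0\}\ \text{ in }L^1_{\rm loc},\qquad \varepsilon^{1-d}\omega(x+\varepsilon\,\cdot)\to\mathcal H^{d-1}|_{\nu(x)^\perp}\ \text{ vaguely}. \tag{2}$$

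## 3. Definable functions

"Definable" means definable in the o-minimal structure $\mathbb R_{\rm an}$, that is, globally subanalytic. Semialgebraic sets are definable, as are restrictions to a closed cube of functions analytic near that cube. Anything obtained from definable objects by a first-order formula is definable; this includes closures, limits, suprema and derivatives. We use the following standard facts [vdD, DM].

* **(D1)** In a definable family of sets, the number of connected components is uniformly bounded.
* **(D2)** Closures and linear images of a definable set do not have larger dimension. A definable subset with empty relative interior in a definable $e$-dimensional manifold has dimension less than $e$. The boundary of a definable subset of $\mathbb R^d$ has dimension less than $d$. Definable subsets of $\mathbb R^d$ of dimension less than $d$ are null sets.
* **(D3)** A definable function $f:(0,1)\to\mathbb R$ is bounded by a power of $1/\ell$ as its argument $\ell$ tends to $0$.

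A set of negative dimension is empty. All cubes are parallel to the axes.

**Lemma 4.** *Let $(E_\tau)$ be a definable family of subsets of $\mathbb R^d$ of dimension at most $e$, where $0\le e<d$. There is $C$ such that, for all $\tau$, all cubes $K$ of side $\ell$ and all $0<r\le\ell$, the set $E_\tau\cap K$ is covered by $C(\ell/r)^e$ cubes of side $r$.*

*Proof.* Let $E=E_\tau\cap K$. Its projections to the $(e+1)$-dimensional coordinate subspaces are null sets. So we can translate the grid of mesh $r$ in such a way that $E$ misses all grid planes of codimension greater than $e$.

For each closed grid cube meeting $E$, choose a face of least dimension that meets $E$; this may be the cube itself. The grid plane $\Pi$ spanned by this face has codimension at most $e$. Since $E$ misses the relative boundary of the face, the relative interior of the face contains a whole connected component of $E\cap\Pi$.

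At most $C(\ell/r)^e$ such planes meet $K$. By (D1), each carries a bounded number of components. Each face belongs to at most $2^d$ cubes. ∎

In particular, a bounded definable set of dimension at most $e$ has finite $\mathcal H^e$-measure, and its $r$-neighbourhood has volume $O(r^{d-e})$.

Let $N\ge1$. Call $b:\mathbb R^d\to\mathbb R$ *$N$-tame with singular set $S$* if $b$ is bounded, compactly supported and definable, and is $C^N$ outside the compact definable set $S$, where $\dim S\le d-1$. For $0<r\le1$ put
$$S_r=S\cup\{k\notin S:\ |\partial^\alpha b(k)|>r^{-|\alpha|}\text{ for some }1\le|\alpha|\le N\}.$$
These sets form a definable family and increase with $r$.

**Lemma 5.** *If $b$ is $N$-tame, then $\int_{\mathbb R^d\setminus S}|\nabla b|<\infty$. The set $S_r$ is covered by $Cr^{1-d+\beta}$ cubes of side $r$, with $\beta=0$ in general and with some $\beta>0$ if $\dim S\le d-2$.*

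*Proof.* By (D1), each set $\{k\notin S:\pm\partial_jb>0\}$ meets every line in the $j$-th coordinate direction in a bounded number of intervals. The integral of $|\partial_jb|$ over each interval is at most $2\sup|b|$. The first claim follows by Fubini's theorem.

Choose finitely many unit vectors $v$ such that each $\partial^\alpha$ with $|\alpha|=j\le N$ is a linear combination of the $\partial_v^j$. For some $c>0$, the set $S_r\setminus S$ is contained in the union of the sets
$$\{k\notin S:|\partial_v^jb(k)|>cr^{-j}\},\qquad 1\le j\le N.$$
By (D1), such a set meets each line parallel to $v$ in a bounded number of intervals, uniformly in $r$. Suppose one of these intervals contains a closed segment of length $j\delta$. The mean value theorem for the $j$-th finite difference with step $\delta$ gives $c(\delta/r)^j\le2^j\sup|b|$. So each interval has length at most $Cr$. Hence $|S_r\cap K|\le Cr\ell^{d-1}$ for every cube $K$ of side $\ell$.

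A grid cube of side $r\le\ell$ that meets $S_r\cap K$ either lies in $S_r\cap3K$ or meets $\partial S_r\cap3K$. We count the first kind by volume and the second kind by Lemma 4. This shows that
$$S_r\cap K\ \text{ is covered by } C(\ell/r)^{d-1}\text{ cubes of side }r. \tag{3}$$
Taking a fixed large $K$ gives the claim with $\beta=0$.

Now let $\dim S\le d-2$. If $S=\emptyset$, then $S_r=\emptyset$ for small $r$. Otherwise, by (D3), there is $\beta\in(0,1]$ such that for small $\ell$
$$\sup\{|\partial^\alpha b(k)|:1\le|\alpha|\le N,\ \operatorname{dist}(k,S)\ge\ell\}\le\ell^{-1/\beta}.$$
Take $\ell=r^\beta$. Then $S_r$ lies in the $\ell$-neighbourhood of $S$, which by Lemma 4 is covered by $C\ell^{2-d}$ cubes of side $\ell$. By (3), $S_r$ is covered by $C\ell^{2-d}(\ell/r)^{d-1}=Cr^{1-d+\beta}$ cubes of side $r$. ∎

## 4. The structure of the symbol

**Proposition 6.** *There are sets $\Sigma\subset Z\subset\mathbb T^d$, images of compact definable sets of dimensions at most $d-2$ and $d-1$ respectively, with the following properties.*

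(a) *$p$ is analytic outside $Z$. Hence $F\subset Z$ and $\mathcal H^{d-1}(F)<\infty$. If $k\notin\Sigma$, then either $p$ agrees almost everywhere near $k$ with an analytic function, or $k\in F$ and $p_+(k)$ commutes with $p_-(k)$.*

(b) *For every $N\geq1$, $p$ is almost everywhere equal to a finite sum of terms $b^{\rm per}(k)\,u(k)v(k)^*$. Here $u,v\in C^\infty(\mathbb T^d;\mathcal K)$, and $b^{\rm per}$ is the periodisation of an $N$-tame function $b$. If $F=\emptyset$, the singular sets can be taken of dimension at most $d-2$.*

(c) *Let $\lambda=dk+\mathcal H^{d-1}|_F$. Define $\sigma=(\sigma_1,\dots,\sigma_d)$ by $\sigma=\nabla p$ outside $Z$ and $\sigma=(p_+-p_-)\,n$ on $F$. Then $\|\sigma\|_1:=\sum_l\|\sigma_l\|_1$ is $\lambda$-integrable, and the distributional gradient of $p$ is $\sigma\lambda$.*

*Proof.* **Step 1: reduction to matrices.** Given $k_0$, choose $\mu'>\max(\mu,E_1(k_0))$ outside the spectrum of $H(k_0)$. By (H1), the spectral projection of $H(k)$ below $\mu'$ is analytic near $k_0$ and has constant finite rank. The Gram–Schmidt process gives an analytic isometry $U(k)$ from a fixed finite-dimensional space onto its range. Then
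$$p=U\mathsf pU^*,\qquad \mathsf p=1_{(-\infty,0)}(M),$$
where $M=U^*(H(k)-\mu)U$ is an analytic Hermitian matrix. Cover $\mathbb T^d$ by the interiors of finitely many small closed cubes $Q$, each with a connected neighbourhood on which such a representation holds. In particular, $\operatorname{rank}p$ and $m$ are bounded.

**Step 2: the sets $Z$ and $\Sigma$.** Fix $Q$. Let $M'=M\oplus0$ be $M$ with one extra zero eigenvalue, and extend $M'$ to a connected complex neighbourhood of $Q$. Put
$$\Delta_j=\det\big(\operatorname{tr}(M')^{a+b}\big)_{0\le a,b<j}.$$
By the Cauchy–Binet formula, $\Delta_j$ is the sum of the squared Vandermonde determinants of all $j$-element selections of eigenvalues. So if there are exactly $j$ distinct eigenvalues, then $\Delta_j\ne0$ and $\Delta_{j'}=0$ for $j'>j$.

Let $j_0$ be the largest index with $\Delta:=\Delta_{j_0}\not\equiv0$. Then $M'(k)$ has at most $j_0$ distinct eigenvalues, with equality exactly where $\Delta(k)\ne0$. There the distinct eigenvalues cannot split, so they and their Riesz projections are locally holomorphic. One eigenvalue is identically zero and the others do not vanish. Hence $\mathsf p$ is analytic at the points of $Q$ outside $Z_Q=Q\cap\{\Delta=0\}$. By (D2), $\dim Z_Q\le d-1$.

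For a multi-index $\alpha$, consider the hypersurface
$$T_\alpha=\{k\in Q^\circ:\partial^\alpha\Delta=0,\ \nabla\partial^\alpha\Delta\ne0\}.$$
Let $Z_\alpha\subset T_\alpha$ be the set where $\Delta$ vanishes to order exactly $|\alpha|+1$. The order of vanishing is bounded on $Q$, so only finitely many $Z_\alpha$ are nonempty. They cover $Z_Q\cap Q^\circ$. Let $\Sigma_Q$ be the closure of $\bigcup_\alpha(Z_\alpha\setminus\operatorname{int}_{T_\alpha}Z_\alpha)$. By (D2), $\dim\Sigma_Q\le d-2$. Let $Z$ and $\Sigma$ be the images in $\mathbb T^d$ of $\bigcup_QZ_Q$ and $\bigcup_Q\Sigma_Q$.

**Step 3: proof of (a).** Let $k_0\in(Z_Q\cap Q^\circ)\setminus\Sigma_Q$. Then $k_0$ is a relative interior point of some $Z_\alpha$. Choose real-analytic coordinates $(k',t)$ centred at $k_0$ with $t=\partial^\alpha\Delta$. Taylor expansion in $t$ shows that $\Delta$ is $t^{|\alpha|+1}$ times an analytic function that is nonzero at $k_0$. So on a small complex polydisc, $\Delta$ vanishes only where $t=0$.

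The $j_0$ eigenvalues $e_a$ and their projections $\Pi_a$ continue analytically along every path in this polydisc that avoids $\{t=0\}$. For each fixed real $k'$, they are holomorphic in $t$ at $t=0$, by Rellich's theorem on one-parameter Hermitian families [Ka, Ch. II, Theorem 6.1]. A small circle in $t$ at $k'=0$ generates the fundamental group, so they are single-valued. Their Laurent coefficients of negative order in $t$ are holomorphic in $k'$ and vanish for real $k'$, so they vanish identically. Thus $e_a$ and $\Pi_a$ are holomorphic on the whole polydisc. By continuity, the $\Pi_a$ are nonzero and satisfy $\Pi_a\Pi_b=\delta_{ab}\Pi_a$ everywhere.

Each $e_a\not\equiv0$ has constant sign on each of the two real sides $\{\pm t>0\}$. Hence $\mathsf p\oplus0=\sum_{a\in I_\pm}\Pi_a$ there, for two fixed index sets $I_\pm$. If $I_+=I_-$, the first alternative in (a) holds. Otherwise the second holds.

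**Step 4: proof of (b).** Choose real $\psi_Q\in C_c^\infty(Q^\circ)$ with $\sum_Q\psi_Q^2=1$ on $\mathbb T^d$. Choose piecewise polynomial functions $\tilde\psi_Q\in C_c^N(Q^\circ)$ equal to $1$ on $\operatorname{supp}\psi_Q$. If $U_a$ denote the columns of $U$, then
$$p=\sum_Q\sum_{a,b}(\tilde\psi_Q\mathsf p_{ab})\,(\psi_QU_a)(\psi_QU_b)^* .$$
The map $M\mapsto1_{(-\infty,0)}(M)$ is semialgebraic. So the real and imaginary parts of $\tilde\psi_Q\mathsf p_{ab}$ are $N$-tame with singular set $Z_Q$.

If $F=\emptyset$, then $I_+=I_-$ always holds in Step 3. Redefine $\mathsf p$ on $(Z_Q\cap Q^\circ)\setminus\Sigma_Q$ as its limit from $Q\setminus Z_Q$. This preserves definability, and $\Sigma_Q$ is now a singular set.

**Step 5: proof of (c).** Integrability follows from (a), (b) and Lemma 5. On $\mathbb T^d\setminus\Sigma$, the formula for the gradient follows from (a) and the divergence theorem. To remove $\Sigma$, multiply a test function by a cutoff that vanishes near $\Sigma$, equals $1$ outside the $r$-neighbourhood of $\Sigma$, and has gradient $O(1/r)$. This neighbourhood has volume $O(r^2)$, the function $\|p\|_1$ is bounded, and $\lambda(\Sigma)=0$. Letting $r\to0$ gives the formula on $\mathbb T^d$. ∎

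Part (a) shows that $W<\infty$. Part (c) gives
$$\hat p(z)=\frac{i}{(2\pi)^d}\int_{\mathbb T^d}\frac{z\cdot\sigma(k)}{|z|^2}\,e^{ik\cdot z}\,\lambda(dk),\qquad z\ne0. \tag{4}$$
By mollification, (c) also gives $\int\|p(k+\xi)-p(k)\|_1\,dk\le C|\xi|$. A difference of orthogonal projections has norm at most $1$, so Parseval's identity yields $\sum_z|e^{i\xi\cdot z}-1|^2\|\hat p(z)\|_2^2\le C|\xi|$. Averaging over $|\xi|\le1/s$, we get
$$\sum_{|z|\ge s}\|\hat p(z)\|_2^2\le C/s,\qquad s\ge1. \tag{5}$$

*Proof of Theorem 2(a).* For a unit vector $n$, the integral $\int|n\cdot\nu|\,d\omega$ is the total variation of $n\cdot\nabla1_\Lambda$. It is positive because $0<|\Lambda|<\infty$. A nonempty $F$ has positive $\mathcal H^{d-1}$-measure, so $W>0$ exactly when $F\ne\emptyset$.

The function $\operatorname{tr}p$ is locally constant outside $Z$. If $F=\emptyset$, then by (c) it is constant almost everywhere. But if $\min E_j<\mu<\max E_j$, then $\operatorname{tr}p\ge j$ on one nonempty open set and $\operatorname{tr}p<j$ on another. Finally, the band edges form a discrete set because $\min E_j\to\infty$. ∎

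## 5. Passing to the lattice

Let $\chi(y)=1$ if $|C_y\cap L\Lambda|>\frac12$, and $\chi(y)=0$ otherwise. Let $\Omega_L$ be the union of the cells with $\chi(y)=1$; there are at most $2|\Lambda|L^d$ of them. Write
$$X=1_{L\Lambda},\qquad Y=1_{\Omega_L},\qquad X^\perp=1-X,\qquad Y^\perp=1-Y.$$
On $\ell^2(\mathbb Z^d;\mathcal K)$, the operator $Y$ is multiplication by the scalar function $\chi$.

Let $O$ be the interior of one cell, or of the union of two cells sharing a face. The Poincaré inequality for functions of bounded variation gives
$$\min(|O\cap L\Lambda|,|O\setminus L\Lambda|)\le CL^{d-1}\omega(O/L).$$
Summing over single cells gives $|L\Lambda\,\triangle\,\Omega_L|\le CL^{d-1}$. Since $\rho$ is bounded and $\int_{\Omega_L}(\rho-\mathcal N(\mu))=0$, formula (1) yields
$$\operatorname{tr}B_L=\mathcal N(\mu)|\Lambda|L^d+O(L^{d-1}),\qquad \|(X-Y)P\|_2^2\le CL^{d-1}. \tag{6}$$

If $\chi$ differs on the two cells forming $O$, the minimum above is at least $\frac12$. Fix a monotone lattice path from $0$ to $z\neq0$. If $\chi(y)\ne\chi(y+z)$, then $\chi$ changes at some step of the translate of this path by $y$. For a fixed step, the corresponding boxes $O$ overlap at most twice as $y$ varies. With $c_0=1+\sqrt d$, we obtain for every $\mathcal E\subset\mathbb Z^d$
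$$\#\{y\in\mathcal E:\chi(y)\ne\chi(y+z)\}\le C|z|L^{d-1}\,\omega\big(\{x:\operatorname{dist}(Lx,\mathcal E)\le c_0|z|\}\big). \tag{7}$$
By (5) and (7),
$$\|Y^\perp PY\|_2^2\le CL^{d-1}\sum_z\min(|z|,L)\,\|\hat p(z)\|_2^2\le CL^{d-1}\log L. \tag{8}$$

Fix a polynomial $g$, and define
$$G(X,P)=(1-X)PX\,g(XPX),\qquad T_g(X)=\operatorname{tr}\big[XPX^\perp G(X,P)\big].$$
Here $G$ is a noncommutative polynomial without constant term. Since $XPX^\perp PX=B_L-B_L^2$, we have $T_g(X)=\operatorname{tr}[B_L(1-B_L)g(B_L)]$.

By (6), both $X^\perp PX-Y^\perp PY$ and $g(XPX)-g(YPY)$ have Hilbert–Schmidt norm $O(L^{(d-1)/2})$. So does $G(X,P)-G(Y,P)$. With (8), the Cauchy–Schwarz inequality gives
$$T_g(X)-T_g(Y)=O\big(L^{d-1}\sqrt{\log L}\big). \tag{9}$$

## 6. Polynomial test functions

**Proposition 7.** *For every polynomial $g$,*
$$\lim_{L\to\infty}\frac{\operatorname{tr}[B_L(1-B_L)g(B_L)]}{L^{d-1}\log L}=W\int_0^1g(t)\,dt .$$

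Fix $R=2c_0$ and a function $0\le\varphi\in C_c^\infty((1,2))$ with $\int\varphi(r)\,dr/r=1$.

### 6.1. A partition of unity along the boundary

**Lemma 8.** *There are smooth functions $\vartheta_{x,\varepsilon}$ on $\mathbb R^d$, for $x\in\partial^*\Lambda$ and $\varepsilon>0$, supported in a fixed ball and with each derivative uniformly bounded, such that*
$$\Theta_\varepsilon(x')=\varepsilon^{1-d}\int\vartheta_{x,\varepsilon}\Big(\frac{x'-x}\varepsilon\Big)\,\omega(dx)$$
*takes values in $[0,1]$. Moreover, for each $x\in\partial^*\Lambda$:*

(i) *$\Theta_\varepsilon=1$ on the closed ball $\bar B(x,R\varepsilon)$ for all sufficiently small $\varepsilon$.*

(ii) *As $\varepsilon\to0$, $\vartheta_{x,\varepsilon}$ converges uniformly to a function $\vartheta_x$, and $\int_{\nu(x)^\perp}\vartheta_x(w+w')\,dw'=1$ whenever $|w\cdot\nu(x)|\le R$.*

*Proof.* Choose $0\le\zeta\in C_c(\mathbb R^d)$ so large on $B(0,R+2)$ that
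$$a_\nu(w):=\int_{\nu^\perp}\zeta(w+w')\,dw'\ge2$$
for all unit vectors $\nu$ and all $w$ with $|w\cdot\nu|\le R+1$. Put $a_\varepsilon(x')=\varepsilon^{1-d}\int\zeta((x'-x)/\varepsilon)\,\omega(dx)$. By (2) and the uniform continuity of $\zeta$, we have $a_\varepsilon(x+\varepsilon w)\to a_{\nu(x)}(w)$ locally uniformly in $w$.

Let $\phi\ge0$ be a smooth function of integral $1$ supported in the unit ball. Define
$$\vartheta_{x,\varepsilon}=\phi*\frac{\zeta}{\max(1,a_\varepsilon(x+\varepsilon\,\cdot))},\qquad \vartheta_x=\phi*\frac\zeta{\max(1,a_{\nu(x)})}.$$
The uniform bounds and the convergence are clear. Note that $a_\nu$ is invariant under translations in $\nu^\perp$. So Fubini's theorem gives
$$\Theta_\varepsilon(x')=\int\phi(v)\min(1,a_\varepsilon(x'-\varepsilon v))\,dv,\qquad \int_{\nu(x)^\perp}\vartheta_x(w+w')\,dw'=\big(\phi*\min(1,a_{\nu(x)})\big)(w).$$
The remaining claims follow. ∎

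### 6.2. The one-dimensional model

On $L^2(\mathbb R)$ let $X_1=1_{\{t<0\}}$, let $\Pi_\pm$ be the projections onto positive and negative frequencies, and let $G_\pm=G(X_1,\Pi_\pm)$.

**Lemma 9.** *$G_\pm$ has an integral kernel $G_\pm(t',t)$, supported in $\{t<0<t'\}$ and bounded by $C|tt'|^{-1/2}$, and*
$$\iint\frac{\pm i\,\varphi(|t-t'|)}{t-t'}\,G_\pm(t',t)\,dt\,dt'=\frac1{2\pi}\int_0^1g .$$

*Proof.* The kernel of $\Pi_\pm$ is $\frac12\delta(t'-t)\pm\frac i{2\pi}\,\mathrm{p.v.}\frac1{t'-t}$. Identify the $L^2$ spaces of the two half-lines with $L^2(\mathbb R)$ by $f\mapsto e^{u/2}f(e^u)$ and $f\mapsto e^{u/2}f(-e^u)$. Then $X_1\Pi_\pm X_1$ and $(1-X_1)\Pi_\pm X_1$ become the convolutions with
$$\tfrac12\delta(v)\mp\mathrm{p.v.}\frac{i}{4\pi\sinh(v/2)}\qquad\text{and}\qquad\pm i\,c(v),\quad c(v)=\frac1{4\pi\cosh(v/2)} .$$
With $\hat c(\xi)=\int e^{-i\xi v}c(v)\,dv$, the corresponding Fourier multipliers are
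$$\tau_\pm(\xi)=\tfrac12(1\mp\tanh\pi\xi)\qquad\text{and}\qquad\pm i\,\hat c(\xi)=\frac{\pm i}{2\cosh\pi\xi}.$$
Let $c_\pm$ be the Schwartz function with $\hat c_\pm=\hat c\cdot g(\tau_\pm)$. For $t=-e^u$ and $t'=e^{u'}$ we get
$$G_\pm(t',t)=\pm i\,|tt'|^{-1/2}c_\pm(u'-u),\qquad \frac{\pm i}{t-t'}=\mp2\pi i\,|tt'|^{-1/2}c(u'-u).$$
Since $\int\varphi(e^u(1+e^v))\,du=1$ for every $v$, the integral in the lemma equals
$$2\pi\int c(v)c_\pm(v)\,dv=\int\frac{g(\tau_\pm(\xi))}{4\cosh^2\pi\xi}\,d\xi=\frac1{2\pi}\int_0^1g .\qquad∎$$

### 6.3. An integral representation of the trace

Write $G=G(Y,P)$. Then $G=Y^\perp GY$, $\|G\|\le C$, and $\|G\|_2^2\le CL^{d-1}\log L$ by (8). Define the weight
$$\Xi(y,y')=\int_1^L\varphi\Big(\frac{|y-y'|}s\Big)\,\Theta_{s/L}\Big(\frac yL\Big)\frac{ds}s\in[0,1].$$
Let $K$ be obtained from $YPY^\perp$ by multiplying its $(y,y')$ entry by $\Xi(y,y')$. It has finitely many nonzero entries. We claim that
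$$\|YPY^\perp-K\|_2^2=o(L^{d-1}\log L). \tag{10}$$

The left side is at most
$$\sum_z\|\hat p(z)\|_2^2\sum_{y:\ \chi(y)\ne\chi(y-z)}\big(1-\Xi(y,y-z)\big).$$
The terms with $|z|<2$ contribute $O(L^{d-1})$ by (7). The terms with $|z|>L$ contribute $O(L^{d-1})$ by (5), since $\chi$ is supported on $O(L^d)$ points. For $2\le|z|\le L$ we have
$$1-\Xi(y,y-z)=\int_1^L\varphi(|z|/s)\big(1-\Theta_{s/L}(y/L)\big)\frac{ds}s,$$
and the integrand vanishes unless $s<|z|<2s$. Put
$$\delta(\varepsilon)=\omega\big(\{x:\Theta_\varepsilon\not\equiv1\text{ on }\bar B(x,R\varepsilon)\}\big).$$
This function is bounded, and it tends to $0$ as $\varepsilon\to0$ by Lemma 8(i). Apply (7) with $\mathcal E=\{y:\Theta_{s/L}(y/L)<1\}$, and then (5). The remaining terms contribute at most
$$C\int_1^LsL^{d-1}\delta(s/L)\sum_{|z|\ge s}\|\hat p(z)\|_2^2\,\frac{ds}s\le CL^{d-1}\int_{1/L}^1\delta(\varepsilon)\frac{d\varepsilon}\varepsilon=o(L^{d-1}\log L).$$
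This proves (10). By the Cauchy–Schwarz inequality,
$$T_g(Y)=\operatorname{tr}(KG)+o(L^{d-1}\log L). \tag{11}$$

Since $G=Y^\perp GY$, we have $\operatorname{tr}(KG)=\sum_{y,y'}\Xi(y,y')\operatorname{tr}_{\mathcal K}[\hat p(y-y')G(y',y)]$. Insert (4) and the definition of $\Theta_\varepsilon$ into this finite sum. With the smooth vector field $\kappa(w)=i\varphi(|w|)\,w/|w|^2$, we obtain
$$\operatorname{tr}(KG)=\frac{L^{d-1}}{(2\pi)^d}\int_1^L\frac{ds}s\int\omega(dx)\int\lambda(dk)\ \Phi_{s,L}(x,k), \tag{12}$$
where
$$\Phi_{s,L}(x,k)=s^{-d}\sum_{y,y'}\vartheta_{x,s/L}\Big(\frac{y-Lx}s\Big)e^{ik\cdot(y-y')}\operatorname{tr}_{\mathcal K}\Big[\kappa\Big(\frac{y-y'}s\Big)\cdot\sigma(k)\ G(y',y)\Big].$$

### 6.4. The blow-up

**Lemma 10.** *Let $x\in\partial^*\Lambda$ and $k\in(\mathbb T^d\setminus Z)\cup(F\setminus\Sigma)$. Then $|\Phi_{s,L}(x,k)|\le C\|\sigma(k)\|_1$, uniformly in $x$, $k$ and $1\le s\le L$. If $s\to\infty$ and $s/L\to0$, then*
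$$\Phi_{s,L}(x,k)\to\begin{cases}0,&k\notin Z,\\[2pt] \dfrac{m(k)\,|n(k)\cdot\nu(x)|}{2\pi}\displaystyle\int_0^1g,&k\in F\setminus\Sigma.\end{cases}$$

*Proof.* **Step 1: the bound.** For a continuous function $f:\mathbb R^d\to\mathcal K$ define
$$(\mathcal Rf)(y)=s^{-d/2}e^{ik\cdot y}f\big((y-Lx)/s\big),\qquad y\in\mathbb Z^d .$$
The functions $\vartheta_{x,\varepsilon}(w)\kappa_l(w-w')$ are supported in a fixed compact set and have uniformly bounded derivatives. Expand them in Fourier series on a large fixed cube, and multiply by fixed cutoffs in $w$ and in $w'$. This gives
$$\vartheta_{x,\varepsilon}(w)\kappa_l(w-w')=\sum_{a,b\in\mathbb Z^d}\gamma_{abl}(x,\varepsilon)f_a(w)\overline{f_b(w')},\qquad \sum_{a,b,l}\sup_{x,\varepsilon}|\gamma_{abl}|<\infty .$$
The $f_a$ are fixed smooth functions, bounded by $1$, with a common compact support. As $\varepsilon\to0$, the coefficients converge to those of $\vartheta_x(w)\kappa_l(w-w')$.

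Each $\sigma_l(k)$ has finite rank. Write $\sigma_l(k)=\sum_ju_{lj}v_{lj}^*$ with $\sum_j\|u_{lj}\|\|v_{lj}\|=\|\sigma_l(k)\|_1$. Then
$$\Phi_{s,L}(x,k)=\sum_{a,b,l,j}\gamma_{abl}(x,s/L)\,\big\langle\mathcal R(f_bv_{lj}),\,G\,\mathcal R(f_au_{lj})\big\rangle. \tag{13}$$
Since $\|\mathcal R(f_au)\|\le C\|u\|$ for $s\ge1$, the bound follows. For the same reason we may pass to the limit term by term in (13).

**Step 2: strong limits.** Define an isometry $J:\ell^2(\mathbb Z^d;\mathcal K)\to L^2(\mathbb R^d;\mathcal K)$ by
$$(J\psi)(w)=s^{d/2}e^{-ik\cdot y}\psi(y)\quad\text{if }Lx+sw\in C_y .$$
For Schwartz $f$, the function $J\mathcal Rf$ is a step approximation of $f$ with mesh $1/s$, so $J\mathcal Rf\to f$ in $L^2$. In particular, the projections $JJ^*$ converge strongly to $1$. Write $\nu=\nu(x)$ and $D=-i\nabla_w$. We claim that, strongly,
$$JYJ^*\to X_\infty:=1_{\{w\cdot\nu<0\}},\qquad JPJ^*\to P_\infty:=p_\infty(D). \tag{14}$$
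Here $p_\infty(\xi)=\lim_{s\to\infty}p(k+\xi/s)$. This limit equals $p(k)$ if $k\notin Z$. If $k\in F$, it equals $p_\pm(k)$ for $\pm\xi\cdot n(k)>0$.

For the first limit, note that $JYJ^*=1_{(\Omega_L-Lx)/s}\,JJ^*$. Let $\mathbb H=Lx+\{w:w\cdot\nu<0\}$. If the cell $C_y$ does not meet $\partial\mathbb H$, the definition of $\chi$ gives
$$|C_y\cap(\Omega_L\triangle\mathbb H)|\le2\,|C_y\cap(L\Lambda\triangle\mathbb H)| .$$
After rescaling, the other cells lie in a slab of width $O(1/s)$. By (2) with $\varepsilon=s/L$, the set $(\Omega_L-Lx)/s$ therefore converges to $\{w\cdot\nu<0\}$ in $L^1_{\rm loc}$. This gives the first limit.

For the second limit, let $f\in L^2(\mathbb R^d;\mathcal K)$ have compactly supported Fourier transform $\hat f$. For large $s$, the Fourier series $\sum_ye^{-ik'\cdot y}(\mathcal Rf)(y)$ equals
$$s^{d/2}e^{-iL(k'-k)\cdot x}\hat f(s(k'-k)),\qquad k'\in k+(-\pi,\pi)^d .$$
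Hence
$$\|\mathcal Rf\|=\|f\|,\qquad P\mathcal Rf=\mathcal R\,p(k+D/s)f .$$
Approximating $\hat f$ by smooth compactly supported functions and using the first identity, we see that $J\mathcal Rf\to f$ for every such $f$. Thus $\|J^*f-\mathcal Rf\|\to0$. Also $p(k+D/s)f\to P_\infty f$ by dominated convergence. Therefore
$$JPJ^*f=J\mathcal R\,p(k+D/s)f+o(1)=J\mathcal RP_\infty f+o(1)\to P_\infty f .$$
Such $f$ are dense, so (14) holds.

Since $J^*J=1$, we have $JGJ^*=G(JYJ^*,JPJ^*)$. By (14), this converges strongly to $G_\infty=G(X_\infty,P_\infty)$. So each scalar product in (13) converges to $\langle f_bv_{lj},G_\infty f_au_{lj}\rangle$.

**Step 3: evaluation.** If $k\notin Z$, or if $k\in F$ and $n\cdot\nu=0$, then $P_\infty$ commutes with $X_\infty$. Thus $G_\infty=0$ and the limit is zero.

Now let $k\in F\setminus\Sigma$ with $n\cdot\nu\ne0$. Reversing $n$ exchanges $p_\pm$ and does not change $\sigma$, so we may assume $n\cdot\nu>0$. The projections $p_\pm=p_\pm(k)$ commute by Proposition 6(a). Hence
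$$Q_+=p_+(1-p_-),\qquad Q_-=p_-(1-p_+),\qquad p_+p_-$$
are mutually orthogonal projections. They satisfy
$$\operatorname{rank}Q_++\operatorname{rank}Q_-=m(k),\qquad \operatorname{tr}(\sigma_lQ_\pm)=\pm n_l\operatorname{rank}Q_\pm .$$

Use the coordinates $w=w_\perp+tn$ with $w_\perp\in\nu^\perp$. Then $dw=(n\cdot\nu)\,dw_\perp dt$, $X_\infty=1_{\{t<0\}}$ and $n\cdot D=-i\partial_t$. Letting the operators of Lemma 9 act in the variable $t$, we get
$$P_\infty=\Pi_+Q_++\Pi_-Q_-+p_+p_-,\qquad G_\infty=G_+Q_++G_-Q_- .$$
The kernels $G_\pm(t',t)$ are locally integrable, so we may resum the Fourier series in the limit of (13). Since $n\cdot\kappa((t-t')n)=i\varphi(|t-t'|)/(t-t')$, the limit is
$$(n\cdot\nu)\sum_\pm\operatorname{rank}Q_\pm\iint\Big(\int_{\nu^\perp}\vartheta_x(w_\perp+tn)\,dw_\perp\Big)\frac{\pm i\,\varphi(|t-t'|)}{t-t'}\,G_\pm(t',t)\,dt\,dt' .$$
On the support of the integrand $|t|\le2\le R$, so the inner integral equals $1$ by Lemma 8(ii). Lemma 9 now gives the stated limit. ∎

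*Proof of Proposition 7.* Substitute $s=L^\theta$, $0<\theta<1$, in (12). Then $ds/s=\log L\,d\theta$. For fixed $\theta$ we have $s\to\infty$ and $s/L\to0$. Lemma 10 applies to $\lambda$-almost every $k$, and $\|\sigma\|_1$ is $\lambda$-integrable. By dominated convergence,
$$\frac{\operatorname{tr}(KG)}{L^{d-1}\log L}\to W\int_0^1g .$$
Now use (9) and (11). ∎

## 7. Proof of Theorem 3

Assume (M). Fix $q\in(0,1]$ and an integer $N>2d/q$. For a bounded compactly supported function $f$ on $\mathbb R^d$, let $\operatorname{Op}(f)$ be the bounded operator on $\ell^2(\mathbb Z^d)$ with matrix $(2\pi)^{-d}\int_{\mathbb R^d}e^{ik\cdot(y-y')}f(k)\,dk$. Its symbol is $f^{\rm per}$.

Let $r=2^{-j}\in[1/L,1]$. Split $\mathbb Z^d$ into the blocks $K_a=\{y:ry\in a+[0,1)^d\}$, $a\in\mathbb Z^d$, and write $1_a$ for their indicators. By (M), the $t$-neighbourhood of $\partial(L\Lambda)$ has volume at most $C(L^{d-1}t+t^d)$ for every $t>0$. If $\chi$ is not constant on $K_a\cup K_{a+z}$, then the cube $r^{-1}(a+[0,1)^d)$ lies within distance $C\langle z\rangle/r$ of $\partial(L\Lambda)$, where $\langle z\rangle=1+|z|$. Hence
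$$\#\{a:\chi\text{ is not constant on }K_a\cup K_{a+z}\}\le C(Lr)^{d-1}\langle z\rangle^d. \tag{15}$$

**Lemma 11.** *Let $f$ be supported in $k_0+[-r,r]^d$, with $|f|\le1$. The following bounds hold uniformly in $f$, $k_0$, $r$ and $a$.*

(i) *$\|1_a\operatorname{Op}(f)\|_q^q\le C$.*

(ii) *If moreover $f\in C^N$ and $|\partial^\alpha f|\le r^{-|\alpha|}$ for $|\alpha|\le N$, then $\|[\chi,\operatorname{Op}(f)]\|_q^q\le C(Lr)^{d-1}$.*

*Proof.* Conjugating by $e^{ik_0\cdot y}$, we may assume $k_0=0$. The map
$$\mathcal J:L^2([-1,1]^d)\to\ell^2(\mathbb Z^d),\qquad (\mathcal J\psi)(y)=\Big(\frac r{2\pi}\Big)^{d/2}\int e^{ir\xi\cdot y}\psi(\xi)\,d\xi,$$
is an isometry, and $\operatorname{Op}(f)=\mathcal Jf(r\,\cdot)\mathcal J^*$. The block $K_a$ has $r^{-d}$ points. Expanding $e^{i\xi\cdot(ry-a)}$ in its power series therefore gives
$$1_a\mathcal J=\sum_\alpha\frac1{\alpha!}\,e_{a,\alpha}\psi_{a,\alpha}^*,\qquad\|e_{a,\alpha}\|\le1,\qquad\psi_{a,\alpha}(\xi)=\xi^\alpha e^{-i\xi\cdot a}.$$
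Since $\sum_\alpha(\alpha!)^{-q}<\infty$, the $q$-triangle inequality gives (i).

Under the hypothesis of (ii), integration by parts gives
$$|\langle\psi_{a,\alpha},f(r\,\cdot)\psi_{a',\alpha'}\rangle|\le C(1+|\alpha|+|\alpha'|)^N\langle a-a'\rangle^{-N}.$$
Thus $\|1_a\operatorname{Op}(f)1_{a'}\|_q^q\le C\langle a-a'\rangle^{-Nq}$. The block $1_a[\chi,\operatorname{Op}(f)]1_{a'}$ vanishes if $\chi$ is constant on $K_a\cup K_{a'}$. Summing over the other blocks, using (15) and $Nq>2d$, gives (ii). ∎

**Scalar symbols.** Let $b$ be $N$-tame, with $S_r$ and $\beta$ as in Lemma 5. Put $r_j=2^{-j}$ and $j_L=\lfloor\log_2L\rfloor$. For $0\le j\le j_L$, mollify an indicator function to obtain a smooth $\zeta_j:\mathbb R^d\to[0,1]$ that equals $1$ on the $r_j$-neighbourhood of $S_{r_j}$, vanishes outside the $3r_j$-neighbourhood, and satisfies $|\partial^\alpha\zeta_j|\le C_\alpha r_j^{-|\alpha|}$. With $\zeta_{-1}=1$,
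$$b=\sum_{j=0}^{j_L}b\,(\zeta_{j-1}-\zeta_j)+b\,\zeta_{j_L}.$$

The $j$-th term of the sum vanishes near $S_{r_j}$. So it is $C^N$, with derivatives $O(r_j^{-|\alpha|})$ for $|\alpha|\le N$. By Lemma 5, its support is covered by $Cr_j^{1-d+\beta}$ cubes of side $r_j$. A smooth partition of unity at scale $r_j$ splits it into $Cr_j^{1-d+\beta}$ functions, each satisfying the hypothesis of Lemma 11(ii) up to a uniform constant factor.

The last term splits into $CL^{d-1}$ bounded functions as in Lemma 11(i), with $r=r_{j_L}$. At this scale the support of $\chi$ meets a bounded number of blocks. Altogether,
$$\|[\chi,\operatorname{Op}(b)]\|_q^q\le C\sum_{j=0}^{j_L}r_j^{1-d+\beta}(Lr_j)^{d-1}+CL^{d-1}\le CL^{d-1}\sum_{j=0}^{j_L}2^{-j\beta}. \tag{16}$$

**The Fermi projection.** Put $\mathcal L=L^{d-1}\log L$ if $F\ne\emptyset$, and $\mathcal L=L^{d-1}$ if $F=\emptyset$. For the functions $b$ of Proposition 6(b), the right side of (16) is at most $C\mathcal L$.

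Expand $u$ and $v$ in Proposition 6(b) in Fourier series. Then $P$ is a finite sum of operators
$$\sum_{z,z'\in\mathbb Z^d}\operatorname{Op}(b)\,\mathsf T_{z-z'}\otimes u_zv_{z'}^*, \tag{17}$$
where $\mathsf T_z$ is the lattice shift, and $\|u_z\|$ and $\|v_z\|$ decay faster than any power of $|z|$. By (7), $\|[\chi,\mathsf T_z]\|_q^q\le C|z|L^{d-1}$. Hence (16), (17) and the Leibniz rule for commutators give $\|[Y,P]\|_q^q\le C\mathcal L$.

Multiplying (17) on the left by $1_{C_y}$ makes every term of rank at most one. So $\|1_{C_y}P\|_q^q\le C$. The function $X-Y$ is supported on the $O(L^{d-1})$ cells that meet $\partial(L\Lambda)$. Therefore
$$\|[X,P]\|_q^q\le\|[Y,P]\|_q^q+2\|(X-Y)P\|_q^q\le C\mathcal L .\qquad∎$$

## 8. Proofs of Theorems 1 and 2(b)

Write $h(t)=th(1)+h_0(t)$. By (6), the linear part gives the volume term with error $O(L^{d-1})$. It remains to study $\operatorname{tr}h_0(B_L)=\sum_jh_0(t_j)$, where the $t_j$ are the eigenvalues of $B_L$ in $(0,1)$. We may assume that $h_0$ is real. For $q>0$,
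$$\sum_j[t_j(1-t_j)]^{q/2}=\|X^\perp PX\|_q^q\le\|[X,P]\|_q^q. \tag{18}$$

*Proof of Theorem 1.* By Proposition 7 and the Weierstrass theorem, the positive measures
$$\frac1{L^{d-1}\log L}\sum_jt_j(1-t_j)\,\delta_{t_j}$$
converge weakly on $[0,1]$ to $W\,dt$.

If $\gamma=1$, the function $h_0(t)/(t(1-t))$ is bounded and Riemann integrable. It therefore lies between continuous functions with arbitrarily close integrals, and the theorem follows.

If $\gamma<1$, apply the case just proved to $h_01_{[\varepsilon,1-\varepsilon]}$. By (18) and Theorem 3, the omitted eigenvalues contribute at most
$$C\varepsilon^{\gamma/2}\sum_j[t_j(1-t_j)]^{\gamma/2}\le C\varepsilon^{\gamma/2}L^{d-1}\log L .$$
The omitted part of $I(h)$ is $O(\varepsilon^\gamma)$. Let $L\to\infty$ and then $\varepsilon\to0$. ∎

*Proof of Theorem 2(b).* Let $F=\emptyset$. Under (M), formula (18) and Theorem 3 with $q=\gamma$ give $\sum_j|h_0(t_j)|\le CL^{d-1}$.

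It remains to treat $\gamma=1$ without (M). Apply Theorem 3 with $q=1$ to the cube $[0,1)^d$ and integer $L$. With $X_0=1_{[0,L)^d}$ we get
$$L^{d-1}\sum_{|z|_\infty\le L}|z|_\infty\|\hat p(z)\|_2^2\le\|X_0^\perp PX_0\|_2^2\le\|X_0^\perp PX_0\|_1\le CL^{d-1}.$$
So $\sum_z|z|\,\|\hat p(z)\|_2^2<\infty$. For general $\Lambda$, the first inequality in (8) and the bound (6) now give $\|X^\perp PX\|_2^2\le CL^{d-1}$. By (18) with $q=2$, we conclude that $\sum_j|h_0(t_j)|\le CL^{d-1}$. ∎

## References

[BS] M. Sh. Birman, M. Z. Solomjak, *Spectral Theory of Self-Adjoint Operators in Hilbert Space*, Reidel, 1987.

[BM1] L. Bollmann, P. Müller, The Widom–Sobolev formula for discontinuous matrix-valued symbols, arXiv:2311.06036.

[BM2] L. Bollmann, P. Müller, Enhanced area law in the Widom–Sobolev formula for the free Dirac operator in arbitrary dimension, preprint, 2024.

[DL] A. Deleporte, G. Lambert, Widom's conjecture: variance asymptotics and entropy bounds for counting statistics of free fermions, arXiv:2405.07796.

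[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge Univ. Press, 1998.

[DM] L. van den Dries, C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996), 497–540.

[FLSS] S. Fournais, M. Dam Larsen, R. Seiringer, J. P. Solovej, 2026; result quoted here from [KL, §1.5].

[GK] D. Gioev, I. Klich, Entanglement entropy of fermions in any dimension and the Widom conjecture, Phys. Rev. Lett. 96 (2006), 100503.

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.

[KL] A. Kulikov, M. Dam Larsen, Sharp estimates for eigenvalues of localization operators with applications to area laws, arXiv:2603.23832.

[KP] K. Kurdyka, L. Paunescu, Hyperbolic polynomials and multiparameter real-analytic perturbation theory, Duke Math. J. 141 (2008), 123–149.

[LW] H. J. Landau, H. Widom, Eigenvalue distribution of time and frequency limiting, J. Math. Anal. Appl. 77 (1980), 469–481.

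[LSS] H. Leschke, A. V. Sobolev, W. Spitzer, Scaling of Rényi entanglement entropies of the free Fermi-gas ground state: a rigorous proof, Phys. Rev. Lett. 112 (2014), 160403.

[MZ] P. Ma, D. Zheng, Widom asymptotics for spatial compressions of Schrödinger spectral projections, arXiv:2610.29076.

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge Univ. Press, 2012.

[MS] P. Müller, R. Schulte, Stability of a Szegő-type asymptotics, J. Math. Phys. 64 (2023), 022101.

[PfS] P. Pfeiffer, W. Spitzer, Entanglement entropy of ground states of the Landau Hamiltonian on the half-plane, arXiv:2607.09467.

[PS] B. Pfirsch, A. V. Sobolev, Formulas of Szegő type for the periodic Schrödinger operator, Comm. Math. Phys. 358 (2018), 675–704; arXiv:1612.01747.

[Si] B. Simon, Schrödinger semigroups, Bull. Amer. Math. Soc. 7 (1982), 447–526.

[So1] A. V. Sobolev, Pseudo-differential operators with discontinuous symbols: Widom's conjecture, Mem. Amer. Math. Soc. 222 (2013).

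[So2] A. V. Sobolev, On the Schatten–von Neumann properties of some pseudo-differential operators, J. Funct. Anal. 266 (2014), 5886–5911.

[So3] A. V. Sobolev, Wiener–Hopf operators in higher dimensions: the Widom conjecture for piece-wise smooth domains, Integral Equations Operator Theory 81 (2015), 435–449.

[W] H. Widom, On a class of integral operators with discontinuous symbol, in *Toeplitz Centennial*, Birkhäuser, 1982, 477–500.

[YC] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. 1834, Springer, 2004.
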